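\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On the decomposition of log symplectic manifolds]{On the decomposition of K\"ahler log symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Beauville--Bogomolov decomposition for compact K\"ahler manifolds with a holomorphic log symplectic
structure. The universal cover is the product of a flat symplectic space, compact irreducible symplectic manifolds,
and a factor whose dimension is at most twice the depth of the polar divisor. When the divisor is smooth, we obtain
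the complete list of such manifolds up to finite covers.
\end{abstract}

\maketitle

Let $X$ be a connected complex manifold of dimension $2n$, and let $\pi$ be a holomorphic Poisson structure for which
$\pi^n$ is not identically zero. Write $D$ for the zero divisor of $\pi^n$ and $\sigma:=\pi^{-1}$. We call $\pi$
\emph{log symplectic} if, on a log resolution $\mu:\widehat X\to X$ of $D$ which is an isomorphism over
$X\setminus D$,
\[\mu^*\sigma\in H^0\big(\widehat X,\Omega^2(\log \mu^{-1}D)\big).\]
This condition does not depend on the resolution. The \emph{depth} of $\pi$ is the largest number of poles of
$\mu^*\sigma^n$ passing through one point of $\widehat X$. The basic case is that of a smooth reduced divisor
$D\neq\emptyset$, where $\mu=\mathrm{id}$ and the depth is one. Reduced normal crossing divisors are also allowed.
For projective $X$, the condition says exactly that $(X,D)$ is log canonical \cite[Theorem 1.5]{GKKP}.

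Holomorphic log symplectic structures were introduced by Goto \cite{Goto}. For their real counterparts,
M\u{a}rcu\c{t} and Osorno Torres \cite{MO} proved that a compact manifold which carries one has a class $a\in H^2$
with $a^{n-1}\neq0$. In the orientable case with nonempty singular locus, Cavalcanti \cite{Cav} found a second class
$b$, with $b^2=0$ and $a^{n-1}b\neq 0$. In the holomorphic setting, a smooth $D$ cannot be positive when $n>1$
\cite{CG}, the Fano examples of Picard rank one with normal crossings are known \cite{LP}, and the mixed Hodge
structure of $X\setminus D$ was studied in \cite{Harder}. The closest result to ours is the splitting theorem of
Druel, Pereira, Pym and Touzet \cite{DPPT}: on a compact K\"ahler Poisson manifold, a compact symplectic leaf with
finite fundamental group becomes a direct factor after a finite cover.

The obstructions of \cite{MO,Cav} raise the question of which manifolds are log symplectic. We do not settle the real
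question here. We show that in the K\"ahler category Hodge theory represents $a$ and $b$ by differential forms, and
that these forms split the manifold. No compact leaf is assumed to exist: the symplectic factor is produced from the
divisor. For a smooth divisor this answers the existence question up to finite covers.

An \emph{irreducible symplectic manifold} is a simply connected compact K\"ahler manifold whose holomorphic 2-forms
are the multiples of one symplectic form. We prove two theorems.

\begin{theorem}\label{main}
Let $(X,\pi)$ be a compact K\"ahler log symplectic manifold of dimension $2n$ and depth $k$. Let $s$ be the largest
integer such that $\beta^s\wedge\sigma^{n-s}\neq0$ for some holomorphic $2$-form $\beta$ on $X$. Then $s\geq n-k$, and
the universal cover of $X$ is a product of Poisson manifolds
\[F\times\C^{2m}\times Y_1\times\dots\times Y_r,\qquad \dim F=2(n-s)\leq 2k,\]
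where $\C^{2m}$ has a constant symplectic form and the $Y_i$ are irreducible symplectic manifolds. Moreover, a finite
\'etale cover of $X$ is a Poisson product $X'\times Y_1\times\dots\times Y_r$.
\end{theorem}

\begin{theorem}\label{smooth}
Let $(X,\pi)$ be a compact K\"ahler log symplectic manifold whose divisor is smooth and nonempty. Then a finite
\'etale cover of $X$ is a Poisson product of a compact K\"ahler holomorphic symplectic manifold (possibly a point)
and one of the following:
\begin{itemize}
\item[(a)] a rational surface with a smooth anticanonical curve;
\item[(b)] a manifold obtained from a bundle $\PP(L\oplus\cO)\to T$ by finitely many blow-ups (possibly none).
Here $T$ is a complex torus of odd dimension with a nonzero holomorphic $1$-form $\alpha$, and $L$ is a line bundle
with $\alpha\wedge c_1(L)=0$. Each center is a compact leaf of $\ker\alpha$ in the strict transform of the zero
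section of $L$.
\end{itemize}
Conversely, all these products are log symplectic with smooth divisor.
\end{theorem}

The proofs rest on three lemmas. The first splits the tangent bundle. Its second half is the subcalibration argument
of \cite{DPPT}.

\begin{lemma}\label{split}
In the setting of Theorem \ref{main} we have $s\geq n-k$. There are complementary holomorphic foliations $\cF$ and
$\cG$ on $X$, with $\cG$ of rank $2s$, and a holomorphic $2$-form $\gamma$ with kernel $\cF$. In local coordinates
$(x,y)$ with $\cF=\{dy=0\}$ and $\cG=\{dx=0\}$, one has $\pi=\pi_1(x)+\pi_2(y)$, where $\pi_2$ is the inverse of
$\gamma|_{\cG}$.
\end{lemma}

\begin{proof}
We use the following facts about the compact K\"ahler manifold $\widehat X$ \cite{Del,PS}. Global logarithmic forms
are closed. Deligne's bigrading of the cohomology of $X\setminus D$ gives decompositions
\[H^0\big(\widehat X,\Omega^p(\log\mu^{-1}D)\big)=\bigoplus_{q=0}^p I^{p,q},\qquad
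I^{p,q}\wedge I^{p',q'}\subset I^{p+p',q+q'},\]
in which $I^{p,0}$ is the space of holomorphic $p$-forms. A form of top degree with at most $k$ poles through each
point lies in $\bigoplus_{q\leq k}I^{2n,q}$.

Since $K_X+D$ is trivial, every logarithmic form of top degree is a constant multiple of $\sigma^n$. Hence
$I^{2n,q}=0$ for $q>k$. Write $\sigma=\beta_0+\tau$, with $\beta_0\in I^{2,0}$ and $\tau\in I^{2,1}\oplus I^{2,2}$.
The form $\beta_0$ descends to a holomorphic form on $X$. The product $\beta_0^j\wedge\tau^{n-j}$ lies in
$\bigoplus_{q\geq n-j}I^{2n,q}$, so it vanishes for $j<n-k$. Therefore, if $k<n$, the polynomial
\[(\sigma-t\beta_0)^n/\sigma^n=\big((1-t)\beta_0+\tau\big)^n/\sigma^n\]
is divisible by $(1-t)^{n-k}$. It equals $1$ at $t=0$, so its degree is at least $n-k$. Thus $s\geq n-k$.

Now choose $\beta$ with $\beta^s\wedge\sigma^{n-s}\neq0$, and define $A$ by $\sigma(Au,v)=\beta(u,v)$. Up to sign,
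$A=\pi^\sharp\circ\beta^\flat$, so $A$ is a holomorphic endomorphism of $TX$. It is self-adjoint for $\sigma$, its
characteristic polynomial is constant, and
\[\det(1-tA)=\big((\sigma-t\beta)^n/\sigma^n\big)^2.\]
So $A$ has exactly $2s$ nonzero eigenvalues. Let $\cG$ be the sum of their generalized eigenspaces, and let $\cF$ be
the generalized kernel. The projection $P$ onto $\cG$ along $\cF$ has the form $A\,q(A)$ for a polynomial $q$. Hence
\[\gamma:=\sigma(P\,\cdot\,,\cdot)=\beta(q(A)\,\cdot\,,\cdot)\]
is a holomorphic, and therefore closed, 2-form on $X$. The identities $P=\pm\pi^\sharp\circ\gamma^\flat$ and
$\gamma(Pu,\cdot)=\gamma(u,\cdot)$ show that its kernel is $\cF$ at every point. On $X\setminus D$ the closed form
$\sigma-\gamma$ has kernel $\cG$. So both distributions are integrable. In product coordinates $\gamma$ involves only
$y$ and $\sigma-\gamma$ involves only $x$, which gives the formula for $\pi$.
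\end{proof}

Beauville \cite{Bea00} conjectured that such a pair of foliations always comes from a product decomposition of the
universal cover. We do not use this conjecture. For projective uniruled manifolds with a summand of rank two, which
is relevant to Theorem \ref{smooth}, it was studied in \cite{Hor}.

Sliding along a path in a leaf of $\cF$ gives a linear isomorphism between the fibers of $\cG$ at the endpoints. We
call it the \emph{linear holonomy} of $\cF$ along the path. It depends only on the homotopy class of the path in the
leaf. The next lemma is a standard criterion.

\begin{lemma}\label{product}
Let $\cF$ and $\cG$ be complementary holomorphic foliations on a compact connected complex manifold $M$. Suppose that
the norms of the linear holonomy maps of $\cF$ have a common bound $C$. Then the universal cover of $M$ is the
product of the universal covers of a leaf of $\cF$ and a leaf of $\cG$, and the two foliations are given by the
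factors.
\end{lemma}

\begin{proof}
By \cite{BH}, it suffices to show that paths $c$ tangent to $\cF$ and $d$ tangent to $\cG$, with the same origin,
always span a rectangle: that is, $d$ can be slid along the whole of $c$. Choose $\varepsilon>0$ such that every ball
of radius $2\varepsilon$ lies in a product chart. Suppose first that $d$ has length at most $\varepsilon/C$. Every
path obtained by sliding $d$ has length at most $\varepsilon$, so it can be slid along the next piece of $c$ of
length $\varepsilon$. After finitely many steps we reach the end of $c$. For general $d$, subdivide it, and use the
far side of each rectangle as the path $c$ for the next one.
\end{proof}

The third lemma is the analytic step. Under its hypotheses, the existence of a complementary foliation is due to
Demailly \cite{Dem02} and to Loray, Pereira and Touzet \cite{LPT}. The numerically flat case is treated in
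\cite{DPPT2}. What we need in addition is an invariant metric. We obtain it from an upper bound for the approximating
metrics.

\begin{lemma}\label{psef}
Let $W$ be a compact connected K\"ahler manifold with pseudoeffective canonical bundle, and let $\cG$ be a regular
holomorphic foliation with trivial determinant. Then $\cG$ has a smooth Hermitian metric $h$ with the following
properties.
\begin{itemize}
\item[(i)] The universal cover of each leaf is holomorphically isometric to $\C^p\times Y$, where $Y$ is compact,
simply connected, K\"ahler and Ricci-flat.
\item[(ii)] The linear holonomy of every holomorphic foliation complementary to $\cG$ preserves $h$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N=\dim W$, let $l$ be the rank of $\cG$, and let $w\in H^0(W,\bigwedge^lTW)$ trivialize $\det\cG$. Fix a
K\"ahler form $\kappa$. The letter $C$ denotes positive constants independent of the index $j$ below.

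By hypothesis there is a quasi-plurisubharmonic function $\psi$ with $\ddb\psi\geq\Ric(\kappa)$. Demailly's
regularization theorem \cite[Theorem 4.1]{Dem94} gives smooth functions $\psi_j$ decreasing to $\psi$, and continuous
functions $0\leq\lambda_j\leq C$, such that
\[\ddb\psi_j\geq\Ric(\kappa)-\lambda_j\kappa.\]
The $\lambda_j$ tend to zero wherever the Lelong number of $\psi$ vanishes, hence almost everywhere. By Yau's theorem
\cite{Yau} there are K\"ahler forms
\[\omega_j=\kappa+\ddb\varphi_j,\qquad \sup\varphi_j=0,\qquad \omega_j^N=c_je^{\psi_j}\kappa^N.\]
The normalizing constants $c_j$ converge to some $c>0$. Yau's bounds for $\varphi_j$ and for its Laplacian depend only
on $\kappa$, on an upper bound for $c_je^{\psi_j}$, and on a lower bound for $\Delta_\kappa\psi_j$. Thus
\begin{equation}\label{bounds}
|\varphi_j|\leq C,\qquad \omega_j\leq C\kappa,\qquad \Ric(\omega_j)\leq\lambda_j\kappa.
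\end{equation}
In particular $|w|_{\omega_j}\leq C$. The Bochner formula for the decomposable holomorphic multivector $w$ gives
\begin{equation}\label{bochner}
\begin{split}
\int_W|\nabla w|^2_{\omega_j}\,\omega_j^N
&=\int_W|w|^2_{\omega_j}\tr_{\omega_j}\big(\Ric(\omega_j)|_{\cG}\big)\,\omega_j^N\\
&\leq C\int_W\lambda_j\,\kappa\wedge\omega_j^{N-1}\leq C\int_W\lambda_j\,\kappa^N\longrightarrow0.
\end{split}
\end{equation}

Consider the $(l,0)$-form $\eta_j:=\langle\,\cdot\,,w\rangle_{\omega_j}$. It is decomposable, its kernel is the
$\omega_j$-orthogonal complement of $\cG$, and $\bar\partial\eta_j=\langle\,\cdot\,,\nabla w\rangle_{\omega_j}$. By
\eqref{bounds}, the $\kappa$-norm of a form is at most $C$ times its $\omega_j$-norm. So the $\eta_j$ are uniformly
bounded, and \eqref{bochner} implies
\[\int_W|\bar\partial\eta_j|^2_\kappa\,e^{\psi}\kappa^N\longrightarrow 0.\]
The function $e^{-\psi}$ is locally integrable outside a proper analytic subset \cite{Nad}. Outside this subset, the
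Cauchy--Schwarz inequality gives $\bar\partial\eta_j\to0$ in $L^1_{\mathrm{loc}}$. By the Bochner--Martinelli formula,
a subsequence of the $\eta_j$ converges there, in $L^1_{\mathrm{loc}}$ and almost everywhere, to a holomorphic form
$\eta$. Being bounded, $\eta$ extends to $W$. It is decomposable, and it is closed because $W$ is compact K\"ahler.

The holomorphic function $\eta(w)=\lim|w|^2_{\omega_j}$ is a constant $a$. The determinant of $\omega_j$ is the
product of its determinants on $\cG$ and on $TW/\cG$, and the latter is bounded above. Hence
$|w|^2_{\omega_j}\geq C^{-1}e^\psi|w|_\kappa^2$, and so $a>0$. It follows that $\cE:=\ker\eta$ is a holomorphic
foliation complementary to $\cG$. Choose local coordinates $(x,y)$ with $\cG=\{dx=0\}$ and
$\eta=a\,dy_1\wedge\dots\wedge dy_l$. Then $w=\partial_{y_1}\wedge\dots\wedge\partial_{y_l}$.

By \eqref{bounds} we may assume that $\varphi_j$ converges uniformly, and that $\omega_j$ converges weakly-$*$ in
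$L^\infty$ to a closed semipositive form $\omega$. Then $\omega^N=ce^\psi\kappa^N$ by \cite{BT}. This holds pointwise
almost everywhere, since $\omega$ has bounded coefficients. In our coordinates write
\[\omega_j=\begin{pmatrix}E_j&M_j\\ M_j^*&G_j\end{pmatrix},\]
where $G_j$ is the block corresponding to $y$. Since $\ker\eta_j\to\cE$ almost everywhere and the $\omega_j$ are
bounded, $M_j\to0$ almost everywhere. Thus $\omega$ is block diagonal, with blocks $E$ and $G$, and almost everywhere
\[\det G_j\to a,\qquad \det E_j\to a^{-1}\det\omega.\]
The $d$-th root of the determinant is concave on semipositive $d\times d$ matrices. Passing to weak limits, we get
$\det G\geq a$ and $\det E\geq a^{-1}\det\omega$. But $\det E\,\det G=\det\omega>0$ almost everywhere, so
$\det G=a$.

Since $\omega$ is closed and block diagonal, $G$ does not depend on $x$. It is the complex Hessian of a
plurisubharmonic function $u(y)$ with bounded Laplacian, which solves $\det(u_{i\bar j})=a$. Such a solution is
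$C^{2,\delta}$ for some $\delta>0$ by \cite{Wang}, and hence smooth. Therefore $h:=\omega|_{\cG}$ is a smooth metric
on $\cG$. It is K\"ahler and Ricci-flat on the leaves, and it is invariant under the holonomy of $\cE$.

By Lemma \ref{product}, the universal cover of $W$ is a product $Z\times\widetilde G$, where $\widetilde G$ covers
the leaves of $\cG$. The deck group acts diagonally. Its action on the complete Ricci-flat K\"ahler manifold
$\widetilde G$ is isometric and has compact quotient. The theorem of Cheeger and Gromoll \cite{CheGro} then gives
$\widetilde G=\C^p\times Y$ with $Y$ compact, and isometries respect this splitting. This proves (i).

Any other complement $\cF$ is the graph of a holomorphic map $\phi:\cE\to\cG$. The manifold $Y$ has no nonzero
holomorphic vector fields, so $\phi$ takes values in the directions of $\C^p$. Thus $\phi$ is a holomorphic 1-form on
$W$ with values in a unitary flat bundle, and such a form is closed. On the universal cover $\phi=\sum\phi_i\,dz_i$,
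where the $z_i$ are local coordinates on $Z$. Closedness implies that the $\phi_i$ are constant along
$\widetilde G$. So the holonomy of $\cF$ acts on $\C^p\times Y$ by translations of the first factor. This proves (ii).
\end{proof}

We also need two facts about rational curves on a compact K\"ahler manifold $M$. First, if $K_M$ is not
pseudoeffective, then $M$ is uniruled. This is proved in \cite{BDPP} for projective $M$ and in the preprint
\cite{Ou} in general. In that case a very general point of $M$ lies on a free rational curve, and $K_M$ has negative
degree on it. Second, $M$ has a \emph{rational quotient} \cite{Cam,KMM}. This is a meromorphic map
$f:M\dashrightarrow R$ which restricts to a proper submersion $M^\circ\to R^\circ$ between dense Zariski open sets,
and which has the following properties. Its fibers are rationally connected, hence simply connected and without
nonzero holomorphic forms of positive degree. Every rational curve meeting a very general fiber is contained in it.

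\begin{proof}[Proof of Theorem \ref{main}]
Let $\cF$, $\cG$ and $\gamma$ be as in Lemma \ref{split}. We will show that the linear holonomy of $\cF$ is bounded.

Take for $\mu:\widehat X\to X$ the canonical log resolution of $D$, which commutes with local isomorphisms
\cite{Wlo}. Translations in the coordinates $y$ preserve $D$, so in a product chart $\mu$ is the product of a
resolution in the $x$-variables with the identity in the $y$-variables. Thus $\cF$ and $\cG$ lift to complementary
foliations on the compact K\"ahler manifold $\widehat X$, with $\cF=\ker\mu^*\gamma$. We keep the same notation for
the lifts. The divisor of $\mu^*\sigma^n$ is $E-\Delta$, where $E$ is effective, $\Delta$ is reduced, and the two have
no common component. Their union has simple normal crossings. By a \emph{stratum} we mean $\widehat X$ or a connected
component of an intersection of components of $\Delta$. Every stratum is smooth, is a union of leaves of $\cG$, and
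is not contained in $E$.

Let $f:\widehat X^\circ\to R^\circ$ be the rational quotient of $\widehat X$. Its fibers have trivial normal bundle
and carry no holomorphic 1-forms or 2-forms. Hence $\mu^*\gamma$ is the pullback of a 2-form on $R^\circ$. In
particular, the fibers are tangent to $\cF$, and $\cF$ is the preimage of a distribution on $R^\circ$.

Choose a stratum $W$ which is minimal among those meeting all fibers of $f$. We claim that $K_W$ is
pseudoeffective. By adjunction $K_W=E|_W-\Delta_W$, where $\Delta_W$ is the union of the strata of codimension one in
$W$. If the claim fails, a very general point of $W$ lies on a rational curve in $W$ on which $K_W$ is negative. This
curve is not contained in $E$, so it meets $\Delta_W$. It also lies in a very general fiber of $f$. Hence some
component of $\Delta_W$ meets all fibers, which contradicts the choice of $W$.

The foliations $\cF\cap TW$ and $\cG$ are complementary on $W$, and $\gamma^s$ trivializes $\det\cG^*$. By Lemma
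\ref{psef}, the linear holonomy of $\cF$ along paths in $W$ is bounded.

Next we bound the linear holonomy along paths in a fiber $\Phi$ of $f$, uniformly in $\Phi$. Choose finitely many
coordinate balls $B_i'\Subset B_i$ such that the $B_i'$ cover $\widehat X$ and each $B_i$ is relatively compact in a
product chart. By Lelong's inequality, the connected components of $\Phi\cap B_i$ which meet $B_i'$ have volume at
least a fixed positive constant. All fibers have the same volume, so the number of these components is bounded
independently of $\Phi$. Each of them lies in one plaque of $\cF$, and together they cover $\Phi$. Thus any two
points of $\Phi$ are joined by a path in $\Phi$ whose linear holonomy is a product of a bounded number of bounded
transition matrices. Since $\Phi$ is simply connected, this bounds the linear holonomy of every path in $\Phi$.

Shrink $R^\circ$ so that $W\cap\widehat X^\circ\to R^\circ$ is also a proper submersion. Let $c$ be a path in
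$\widehat X^\circ$ tangent to $\cF$, and lift $f\circ c$ to a path $c'$ in $W$. The fibers over the points of
$f\circ c$ all lie in one leaf of $\cF$. In this leaf, $c$ is homotopic to a path in a fiber, followed by $c'$,
followed by another path in a fiber. So its linear holonomy is bounded independently of $c$.

We have obtained the bound for paths in $X$ that avoid a certain proper analytic subset. Any path tangent to $\cF$
can be pushed slightly along $\cG$ into a leaf that is not contained in this subset. It can then be perturbed inside
the leaf so as to avoid the subset. By continuity the bound holds for all paths.

By Lemmas \ref{split} and \ref{product}, the universal cover of $X$ is a Poisson product $F\times\widetilde G$, with
$\widetilde G$ symplectic of dimension $2s$. A leaf of $\cG$ in $W$ covers a leaf of $\cG$ in $X$. So Lemma
\ref{psef} gives $\widetilde G=\C^p\times Y$. The symplectic form of $\widetilde G$ is bounded for the metric $h$,
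and $Y$ has no nonzero holomorphic 1-forms. By Liouville's theorem, this form is the sum of a constant form on $\C^p$
and a holomorphic form on $Y$. Both are symplectic. Hence $p=2m$, and $Y$ is a symplectic product
$Y_1\times\dots\times Y_r$ of irreducible symplectic manifolds by \cite{Bea83}.

The deck group $\Gamma$ acts diagonally on $F\times\widetilde G$. The group $\mathrm{Aut}(Y)$ is discrete, so
$\Gamma$ also acts diagonally on $\C^{2m}\times Y$. Its action on $Y$ preserves the K\"ahler class induced from $X$.
The stabilizer of a K\"ahler class in the automorphism group of a compact manifold has finitely many components
\cite{Lie}. So $\Gamma$ acts on $Y$ through a finite group, and the kernel of this action defines the cover
$X'\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Here $k=1$. Also $s<n$, because $K_X=-D$ has no nonzero sections. So $s=n-1$. By Theorem \ref{main} we may pass to a
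finite cover, split off the $Y_i$, and assume that
\[X=(S\times\C^{2m})/\Gamma,\]
with $\Gamma$ acting diagonally. Here $S$ is a simply connected K\"ahler surface, whose Poisson structure vanishes
transversally along a smooth nonempty curve $C$. The residue $\alpha$ of $\sigma$ is a nowhere vanishing 1-form on
$C$. The dual vector field is complete, because it comes from the compact manifold $D$. So each component of $C$ is a
quotient of $\C$ by translations.

Suppose first that $S$ is compact. Since $-K_S=C$ is effective and nonzero, $S$ is rational by Castelnuovo's
criterion. The curve $C$ is connected, as $H^1(S,K_S)=0$. The residue of a logarithmic 1-form along $C$ must vanish,
because $[C]\neq0$ in $H^2(S,\C)$. Hence
\[H^0\big(S,TS(-\log C)\big)\cong H^0\big(S,\Omega^1(\log C)\big)=H^0(S,\Omega^1)=0,\]
and $\mathrm{Aut}(S,C)$ is discrete. As before, $\Gamma$ preserves a K\"ahler class on $S$, so it acts through a
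finite group. A finite cover of $X$ is then the product of $S$ and a compact symplectic manifold. This is case (a).

Suppose now that $S$ is not compact. The manifold $X$ is uniruled, and the fibers of its rational quotient are simply
connected and tangent to $\cF$. They cannot be leaves of $\cF$, so they are smooth rational curves. Lift one of them
to a curve $\Phi\subset S$. Then $C\cdot\Phi=2$ and $\Phi^2=0$.

We show that $\Phi$ is a fiber of a proper map. Let $B$ be the normalization of the component of the cycle space of
$S$ through $\Phi$. It is a Riemann surface. The cycles it parametrizes are connected and have the same area. Since
$S$ covers a leaf in a compact manifold, Lelong's inequality bounds their diameter. By Bishop's compactness theorem,
the map from the universal family to $S$ is proper. An irreducible member is disjoint from all the others, because
$\Phi^2=0$ and the areas agree. So this map is finite and bimeromorphic, and therefore an isomorphism. We obtain a
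proper map $p:S\to B$ with connected fibers and general fiber $\PP^1$.

The surface $B$ is simply connected and noncompact. No component of $C$ is rational, so none lies in a fiber, and
$C\to B$ is finite of degree two. Since $\C$ covers the components of $C$, we have $B\cong\C$. All compact curves in
$S$ lie in fibers, so $\Gamma$ preserves the fibration.

Assume that $C$ is connected. Then $C$ is $\C$ or $\C^*$, and $C\to B$ has a finite nonempty set of ramification
points. The group $\Gamma$ preserves this set. It also preserves $\alpha$, so it acts on $C$ by translations. Hence it
acts through a finite group. This is impossible, because $D=(C\times\C^{2m})/\Gamma$ is compact. So $C$ is the union
of two disjoint sections $C_+$ and $C_-$. After passing to a subgroup of index at most two, $\Gamma$ preserves both.

Every reducible fiber contains a $(-1)$-curve, which meets $C$ once and transversally by adjunction. After
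contracting it, the anticanonical curve still consists of two disjoint sections. By induction, every reducible fiber
arises from a smooth one by blowing up points of the two sections. It is therefore a chain of rational curves, with
one end on $C_+$ and the other on $C_-$. In each reducible fiber, contract successively the component meeting $C_-$.
This procedure is $\Gamma$-equivariant, and it ends with a $\PP^1$-bundle over $B$ with two disjoint sections.

The component $(C_+\times\C^{2m})/\Gamma$ of $D$ has trivial canonical bundle and is covered by $\C^{2m+1}$. By
\cite{Bea83}, after replacing $\Gamma$ with a subgroup of finite index, it is a torus $T=(B\times\C^{2m})/\Gamma$. The
contraction descends to $X$. It exhibits $X$ as an iterated blow-up of a bundle $\PP(L\oplus\cO)\to T$, where we take
the image of $C_-\times\C^{2m}$ as the zero section. The centers lie over the images of the sets
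$\{b\}\times\C^{2m}$ with $p^{-1}(b)$ reducible. These images form a closed hypersurface in $T$, so they are finitely
many compact leaves of $\ker\alpha$. The foliation $\cG$ is tangent to both sections, so it defines a holomorphic
connection on $L$ along $\ker\alpha$. Such a partial connection exists if and only if $c_1(L)$ maps to zero in
$H^1(T,\Omega^1/\cO\alpha)$, that is, if and only if $\alpha\wedge c_1(L)=0$. This is case (b).

For the converse, case (a) is immediate. In case (b), a partial connection gives local logarithmic connection forms
$\theta$ on $\PP(L\oplus\cO)$, well defined modulo $\alpha$. Let $\dim T=2m+1$, and choose a constant 2-form $\beta$
on $T$ with $\alpha\wedge\beta^m\neq0$. Then
\[\sigma=\alpha\wedge\theta+\beta\]
is a global nondegenerate logarithmic form, with poles along the two sections. It is closed by \cite{Del}. The leaves
of $\ker\alpha$ in these sections are symplectic leaves. Near a point of such a leaf, the structure is the product of
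a symplectic manifold and $(\C^2,\,dz/z\wedge dw)$. After blowing up the origin of $\C^2$, this form has no zeros and
has a simple pole along the strict transform of $\{z=0\}$ only. So each blow-up is again log symplectic with smooth
divisor.
\end{proof}

\begin{remark*}\rm
The bound $\dim F\leq2k$ is attained by the product of $k$ rational surfaces with smooth anticanonical curves. It
shows that a Fano log symplectic manifold of dimension $2n$ has depth at least $n$, and so does a simply connected
one without a symplectic factor. The flat factor need not split off on a finite cover, as one sees from
$\PP^1\times T$ with $T$ a simple three-dimensional torus.
\end{remark*}

\begin{remark*}\rm
The proof of Lemma \ref{psef} does not require $w$ to be nowhere zero: this follows from $\eta(w)=a>0$. So it applies
to the last nonzero power of any holomorphic Poisson structure $\pi$ on a compact K\"ahler manifold which is not
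uniruled. The leafwise symplectic form, extended by zero on $\cE$, is then holomorphic and hence closed. Thus the
universal cover is a Poisson product $Z\times\C^{2m}\times Y_1\times\dots\times Y_r$, with the zero Poisson structure
on $Z$.
\end{remark*}

\end{document}
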